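\documentclass[10pt,a4paper,twoside]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ol}{\mathfrak{o}}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}

\begin{document}
\title[Non-noetherian deformation rings]{On non-noetherian deformation rings of supersingular representations}
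\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth representation of a locally profinite group with only scalar endomorphisms has a universal deformation ring over any residue field. For $p$-adic Lie groups and finite residue fields this is a theorem of T. Schmidt. Our main result is that the ring need not be noetherian, even for a supersingular representation. For every prime $p$ and every finite extension $F\neq\Q_p$ there is an admissible absolutely irreducible representation of ${\rm PGL}_2(F)$ over $\F_p$, of maximal Gelfand--Kirillov dimension, whose universal deformation ring is a power series ring in infinitely many variables. Its lifts are absolutely irreducible admissible unitary Banach space representations without an infinitesimal character.
\end{abstract}
\maketitle

\section{Introduction}

Let $\ol$ be a complete local noetherian ring with residue field $k$, and let $\rho$ be a smooth representation of a group $G$ over $k$ with $\End_G(\rho)=k$. If $G$ is locally $\Q_p$-analytic and $k$ is finite of characteristic $p$, then T. Schmidt has shown that $\rho$ has a universal deformation ring $R(G,\ol,\rho)$ (\cite{Schmidt}, Thm. 3.8). This ring is noetherian exactly when $\Ext^1_G(\rho,\rho)$ has finite dimension. That paper expects the hypothesis on $k$ to be unnecessary, and it leaves the geometry of the ring open. We take up both points.

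We first prove the existence of $R(G,\ol,\rho)$ for every field $k$ and every locally profinite group $G$ (Thm. \ref{rep}). Our main result (Thm. \ref{main}) concerns $G={\rm PGL}_2(F)$, where $p$ is any prime and $F\neq\Q_p$ is any finite extension of $\Q_p$. It provides an admissible, absolutely irreducible, supersingular representation $\rho$, defined over $\F_p$, such that
\[\dim_k\Ext^1_G(\rho,\rho)=\infty\qquad\text{and}\qquad R(G,\ol,\rho)\cong\ol[[X_i:i\in\mathcal I]]\]
with an infinite set $\mathcal I$. The restriction of $\rho$ to ${\rm PGL}_2(\OF)$ is injective, so $\rho$ has the largest possible Gelfand--Kirillov dimension $3[F:\Q_p]$.

The closest earlier work is that of J. Hauseux, T. Schmidt and C. Sorensen (cf. \cite{HSS}). Under mild hypotheses they show that parabolic induction preserves deformation rings. They point out that for supersingular $\rho$ the finiteness of $\Ext^1_G(\rho,\rho)$ is known only for tori and, by work of V. Pa\v{s}k\=unas (cf. \cite{PasExt}), for ${\rm GL}_2(\Q_p)$. By our result it fails for ${\rm GL}_2(F)$ whenever $F\neq\Q_p$. Two other finiteness properties are known to fail for these groups: supersingular representations are not finitely presented (cf. \cite{Schraen}, \cite{Wu}), and irreducible representations need not be admissible (cf. \cite{Le}, \cite{GLS}, \cite{LS}, \cite{Huang}). In the opposite direction, the Gelfand--Kirillov dimension equals $[F:\Q_p]$ for many representations of global origin (cf. \cite{BHHMS}). For $p>2$ the same holds for infinite dimensional admissible Banach space representations with an infinitesimal character, by work of R. Sorgdrager and J. Zhao (cf. \cite{Sorg}, \cite{Zhao}). The lifts of $\rho$ show that this last hypothesis does not follow from absolute irreducibility, which answers a question going back to G. Dospinescu and B. Schraen (cf. \cite{DS}). Our method says nothing about the deformation rings of the representations of global origin.

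\bigskip

Following V. Pa\v{s}k\=unas and C. Breuil (cf. \cite{PasCoeff}, \cite{BP}), we obtain representations $\Omega$ of $G$ by gluing injective representations of the stabilizers of a vertex and of an edge of the tree. Usually one then passes to an irreducible subrepresentation of $\Omega$. We show that for a random gluing $\Omega$ is already irreducible. The proof compares the number of possible subrepresentations on the two sides with the probability that they match. It is an asymptotic analogue of the dimension count for general representations of quivers (cf. \cite{Schofield}), and it does not exhibit an explicit gluing.

Section 2 collects what we need about filtrations on Iwasawa algebras. In section 3 we prove representability and state the main result. Section 4 contains the two estimates on which the count rests; the hypothesis $F\neq\Q_p$ enters only in the second. The count is carried out in section 5, and section 6 treats Banach space representations.

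\section{Filtered Iwasawa algebras}

\subsection{Notation}
Let $F/\Q_p$ have degree $d$, ring of integers $\OF$, uniformizer $\varpi$ and residue field $\F_q$. We normalize $|p|=p^{-1}$ and put $\lambda:=|\varpi|^{-1}$, so that $\lambda^d=q$ and $1<\lambda\leq p$. Unless stated otherwise, $G={\rm PGL}_2(F)$ and $k$ is a finite field of characteristic $p$. Put
\[ n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad t(y)=\begin{pmatrix}\exp y&0\\0&1\end{pmatrix},\quad \bar n(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\]
\[ s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \Pi=\begin{pmatrix}0&1\\\varpi&0\end{pmatrix},\quad t_0=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix}.\]
Let $K={\rm PGL}_2(\OF)$, let $I\subset K$ be the upper Iwahori subgroup with pro-$p$ Sylow subgroup $I_1$, and let $J=I\cup\Pi I$. Then $[K:I]=q+1$, $[J:I]=2$, and $G$ is the amalgam $K*_IJ$ (cf. \cite{Serre}, II.1).

Let $H$ be the image of $1+p^5M_2(\OF)$ in $G$. It is a uniform group, normal in $K$, and $[H,H]\subseteq H^{p^5}$. Its elements are uniquely of the form $n(x)t(y)\bar n(z)$ with $x,y,z\in p^5\OF$. The algebra $\La:=k[[H]]$ is a local noetherian domain. By a \emph{module} we mean a finitely generated $\La$-module. The duality $S\mapsto S^\vee=\Hom_k(S,k)$ is an anti-equivalence between admissible $H$-representations and modules.

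A $G$-representation $\pi$ over $k$ is called \emph{supersingular} if it is admissible and absolutely irreducible and $\pi\otimes\bar k$ is not a subquotient of a principal series. Such a $\pi$ has infinite dimension.

\subsection{Weights and volumes}\label{weights}
Choose a $\Z_p$-basis $\xi_1,\dots,\xi_d$ of $\OF$ with $|\sum a_j\xi_j|=\max|a_j\xi_j|$ for all $a_j\in\Z_p$. The elements $n(p^5\xi_j)$, then $t(p^5\xi_j)$, then $\bar n(p^5\xi_j)$ form an ordered basis $g_1,\dots,g_{3d}$ of $H$, divided into three \emph{blocks}. Put $b_i=g_i-1$. Every element of $\La$ is uniquely a power series in the ordered monomials $b^\alpha$, $\alpha\in\N^{3d}$ (cf. \cite{DDMS}, Ch. 7).

A \emph{weight} is a vector $w\in\R_{>0}^{3d}$ with $\max w_i<p^3\min w_i$. Give $b_i$ the degree $w_i$. For real $n$ let $\Fil^n_w\La$ be the closed span of the words in the $b_i$ of degree $\geq n$. The commutator $b_ib_j-b_jb_i$ lies in the $p^5$-th power of the maximal ideal, so it has degree $>w_i+w_j$. Hence $\Fil_w^n\La$ is the closed span of the $b^\alpha$ with $w\cdot\alpha\geq n$, and $\gr_w\La$ is a polynomial ring in the symbols of the $b_i$. The filtration is preserved by the anti-involution $h\mapsto h^{-1}$. For a module $M=S^\vee$ put
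\[\Fil_w^nM:=(\Fil_w^n\La)M,\qquad S_w(n):=\{x\in S:(\Fil^n_w\La)x=0\}.\]
Then $S_w(n)$ is dual to $M/\Fil^n_wM$.

We recall the theory of standard monomials. Fix generators $\mu_1,\dots,\mu_r$ of $M$ and positive reals $\ell_1,\dots,\ell_{3d},\ell'_1,\dots,\ell'_r$ which are linearly independent over $\Q$. Order the monomials $(\alpha,j)$ of $\La^r$ by $w\cdot\alpha$, and break ties by $\ell\cdot\alpha+\ell'_j$. The leading monomial of a series is the smallest one occurring in it. Let $\Delta$ be the set of monomials which are not the leading monomial of a relation between the $\mu_j$. By successive division, every element of $M$ is uniquely a convergent linear combination of the $b^\alpha\mu_j$ with $(\alpha,j)\in\Delta$. It lies in $\Fil^n_wM$ if and only if only terms with $w\cdot\alpha\geq n$ occur.

The complement of $\Delta$ is stable under adding $\N^{3d}$. So $\Delta$ is a finite disjoint union of translates of orthants $\N^\tau$ with $\tau\subseteq\{1,\dots,3d\}$. The largest $|\tau|$ which occurs is the Gelfand--Kirillov dimension $\delta(M)$. Fix an integer $\delta\geq1$ and suppose $\delta(M)\leq\delta$. For $|\tau|=\delta$ let $m_\tau$ be the number of translates of $\N^\tau$ in this decomposition. We call the $m_\tau$ the \emph{multiplicities of $M$ at $w$}, and we write $w^{-\tau}:=\prod_{i\in\tau}w_i^{-1}$. Counting lattice points gives
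\[\vol_M(w):=\lim_{n\to\infty}\frac{\delta!}{n^\delta}\dim S_w(n)=\sum_\tau m_\tau w^{-\tau}.\]
This \emph{volume} vanishes if and only if $\delta(M)<\delta$. In that case we call $M$ \emph{small}. For $x\in\R$ we write $x^\pm=\max(\pm x,0)$.

\begin{lem}\label{vol}
Let $m_\tau$ be the multiplicities of $M=S^\vee$ at $w$, and let $w'$ be any weight.
\begin{itemize}
\item[(i)] We have $\vol_M(w')\leq\sum_\tau m_\tau(w')^{-\tau}$.
\item[(ii)] We have
\[\limsup_{n\to\infty}\frac{\delta!}{n^\delta}\dim\frac{S_w(n)+S_{w'}(n)}{S_w(n)}\leq\sum_\tau m_\tau\int_{\R_{\geq0}^\tau}(e^{-w'\cdot x}-e^{-w\cdot x})^+dx.\]
\item[(iii)] For a submodule $L\subseteq M$ there is $c\in\N$ with $L\cap\Fil_w^{n+c}M\subseteq\Fil^n_wL$ for all $n$. Moreover $\vol_M=\vol_L+\vol_{M/L}$.
\end{itemize}
\end{lem}
\begin{proof}
The space $M/\Fil^n_{w'}M$ is spanned by the monomials in $\Delta$ with $w'\cdot\alpha<n$, which gives (i). The dual of $S_w(n)+S_{w'}(n)$ is $M/(\Fil^n_wM\cap\Fil^n_{w'}M)$. It is spanned by the monomials in $\Delta$ with $\phi(\alpha):=\min(w\cdot\alpha,w'\cdot\alpha)<n$. By homogeneity, $\delta!$ times the Lebesgue measure of $\{\phi<1\}\subset\R^\tau_{\geq0}$ equals $\int e^{-\phi}$. This gives (ii).

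For (iii), give $L$ the induced filtration and lift finitely many homogeneous generators of $\gr L$. Any bound $c$ for their degrees has the required property, by successive approximation. Additivity follows from $\Fil^n_wL\subseteq L\cap\Fil^n_wM\subseteq\Fil_w^{n-c}L$.
\end{proof}

\subsection{Conjugation}
For $u,v\in[\lambda^{-1},\lambda]$ and $h=n(x)t(y)\bar n(z)\in H$ put
\[\omega_{u,v}(h):=p^{-5}\min(u/|x|,\,1/|y|,\,v/|z|).\]
Then $w(u,v):=(\omega_{u,v}(g_i))_i$ is a weight, and we use $u,v$ as a subscript in its place. We abbreviate $S(n):=S_{1,1}(n)$. For an $I$-representation $S$ let $S^\Pi$ be the same space with $g$ acting by $\Pi g\Pi^{-1}$.

\begin{lem}\label{conj}
Let $v\leq1\leq u$.
\begin{itemize}
\item[(i)] Conjugation by $I$ preserves $\Fil_{u,v}\La$, and conjugation by $s$ carries it to $\Fil_{v,u}\La$. In particular $K$ preserves $\Fil_{1,1}\La$.
\item[(ii)] There is a constant $\kappa$ such that every admissible $I$-representation $S$ satisfies
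\[S_{u,v}(n-\kappa)\subseteq(S^\Pi)_{\lambda v,u/\lambda}(n)\subseteq S_{u,v}(n+\kappa).\]
\end{itemize}
\end{lem}
\begin{proof}
Writing $h=\prod g_i^{a_i}$ shows that $h-1$ has degree $\geq\omega_{u,v}(h)$. So $\Fil^n_{u,v}\La$ is the closed span of all products $\prod(h_j-1)$ with $\sum\omega_{u,v}(h_j)\geq n$. On $\mathfrak{pgl}_2(F)$ consider the norm
\[\left\|\begin{pmatrix}y&x\\z&0\end{pmatrix}\right\|=\max(|x|/u,|y|,|z|/v).\]
The coordinates of $\log h$ differ from $(x,y,z)$ by at most $p^{-4}\max(|x|,|y|,|z|)$. Therefore $\omega_{u,v}(h)=p^{-5}\|\log h\|^{-1}$. Since $\lambda^{-1}\leq v\leq1\leq u\leq\lambda$, the norm is invariant under $n(\OF)$, $\bar n(\varpi\OF)$ and the diagonal matrices in $K$, hence under $I$. The element $s$ exchanges $u$ and $v$. This proves (i).

Let $w'=w(\lambda v,u/\lambda)$. The symbols of the $b^\beta b^{p\alpha}$ with $0\leq\beta_i<p$ are a basis of $\gr_{w'}\La$. So, for a suitable $\kappa$, the ideal $\Fil^n_{w'}\La$ lies in the left ideal generated by the $b^{p\alpha}$ with $pw'\cdot\alpha\geq n-\kappa$. Now $b_i^p=g_i^p-1$, and $\Pi g_i^p\Pi^{-1}$ is an element of $H$ on which $\omega_{u,v}$ takes the value $pw'_i$. This gives the first inclusion in (ii). The second follows by symmetry.
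\end{proof}

In particular, an admissible $J$-representation $S$ satisfies
\begin{equation}\label{shift}\Pi S(n)\subseteq S_{\lambda,1/\lambda}(n+\kappa)\subseteq S(\lambda(n+\kappa)).\end{equation}

\subsection{A splitting lemma}\label{hull}
Let $\delta(M)=\delta$ and $c:=3d-\delta$. Put
\[\tilde M:=\Ext^c_\La(\Ext^c_\La(M,\La),\La).\]
We use the following standard facts about the Auslander regular ring $\La$ (cf. \cite{Bjork}, \cite{LvO}, Ch. III).
\begin{itemize}
\item[(a)] We have $\Ext^i_\La(M,\La)=0$ for $i<c$. The module $\Ext^c_\La(M,\La)$ has dimension $\delta$ and no nonzero small submodule.
\item[(b)] The biduality map $M\to\tilde M$ has small kernel and cokernel.
\item[(c)] For a rational weight and good filtrations, the support of $\gr M$ and its $\delta$-dimensional cycle do not depend on the good filtration, and the cycle is additive. For a suitable good filtration, $\gr\Ext^c_\La(M,\La)$ is a subquotient of $\Ext^c_{\gr\La}(\gr M,\gr\La)$. It is therefore supported on the $\delta$-dimensional components of the support of $\gr M$.
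\end{itemize}
The Ext groups and the biduality map do not change when $H$ is replaced by an open subgroup. If $M$ is the dual of an admissible $G$-representation, then by transport of structure so is $\tilde M$, and $M\to\tilde M$ is $G$-equivariant (cf. \cite{Kohlhaase}, \S3).

The next lemma is a noncommutative form of Hartshorne's connectedness theorem (cf. \cite{Hartshorne}). For initial ideals in the commutative case see \cite{KS}, and for a microlocal argument of the same kind see \cite{KV}.

\begin{lem}\label{split}
Let $m_\tau$ be the multiplicities of $M$ at $w$. Suppose that $\{\tau:m_\tau>0\}=\mathcal T^+\sqcup\mathcal T^-$, where $|\tau\cap\tau'|\leq\delta-2$ for $\tau\in\mathcal T^+$ and $\tau'\in\mathcal T^-$. Then $\tilde M=M^+\oplus M^-$ with
\[\vol_{M^\pm}(w')\leq\sum_{\tau\in\mathcal T^\pm}m_\tau(w')^{-\tau}\]
for all weights $w'$, and equality holds for $w'=w$.
\end{lem}
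\begin{proof}
By (b) we have $\vol_{\tilde M}=\vol_M$, so we may assume that both sets are nonempty. Choose finitely many relations whose leading monomials generate the complement of $\Delta$. Take $\epsilon>0$ small, and give the $b_i$ and $\mu_j$ rational degrees very close to $w_i+\epsilon\ell_i$ and $\epsilon\ell'_j$. Then the leading monomial of each chosen relation is its only term of lowest degree. In this proof $\gr$ refers to these rational degrees.

The module $\gr M$ is a quotient of the monomial module with basis $\Delta$. Let $\mathbb A^\tau$ denote the coordinate subspace of ${\rm Spec}\,\gr\La$ given by $\tau$, and put $Z^\pm=\bigcup_{\tau\in\mathcal T^\pm}\mathbb A^\tau$. By (b) and (c), $\gr\tilde M$ is supported on $Z^+\cup Z^-$, and its cycle is at most $\sum m_\tau[\mathbb A^\tau]$. The intersection $Y=Z^+\cap Z^-$ has codimension $\geq c+2$.

Choose nonzero homogeneous generators $f_i$, $i\in A^\pm$, of the ideal of $Z^\pm$. For $A\subseteq A^+\sqcup A^-$ let $\La_A$ be the microlocalization of $\La$ at the multiplicative set generated by the $f_i$ with $i\in A$. It is a complete filtered ring, flat over $\La$, and $\gr(\La_A\otimes_\La L)$ is the corresponding localization of $\gr L$ for every module $L$ (cf. \cite{AWZ}, \S4). Form the augmented \v{C}ech complex of bimodules $\mathcal C^i=\bigoplus_{|A|=i}\La_A$, $i\geq0$. The complex $\gr\mathcal C$ computes the local cohomology of $\gr\La$ along $Y$, which vanishes in degrees $<c+2$. By completeness $H^i(\mathcal C)=0$ for $i<c+2$.

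Let $P^\bullet$ be the $\La$-dual of a finite free resolution of $\Ext^c_\La(M,\La)$. It is a complex of free modules in degrees $\geq0$, so $\mathcal C\otimes_\La P^\bullet$ has no cohomology in degrees $<c+2$. By (a) its first nonzero cohomology group is $H^c(P^\bullet)=\tilde M$. In the spectral sequence with $E_2^{ij}=H^i(\mathcal C\otimes_\La H^j(P^\bullet))$ the terms $E_2^{0,c}$ and $E_2^{1,c}$ survive, so they vanish. This says that
\[\tilde M=\ker\Big(\bigoplus_i\La_{\{i\}}\otimes_\La\tilde M\longrightarrow\bigoplus_{i<j}\La_{\{i,j\}}\otimes_\La\tilde M\Big).\]
For $i\in A^+$ and $j\in A^-$ the product $f_if_j$ vanishes on the support of $\gr\tilde M$, so $\La_{\{i,j\}}\otimes_\La\tilde M=0$. Hence $\tilde M=M^+\oplus M^-$, where $M^\pm$ consists of the elements whose components indexed by $A^\pm$ vanish. By flatness $\La_{\{i\}}\otimes_\La M^\pm=0$ for $i\in A^\pm$. Thus $\gr M^\pm$ is supported on $Z^\pm$.

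Take a graded prime filtration of $\gr M^\pm$. Its quotients of dimension $\delta$ are coordinate rings of spaces $\mathbb A^\tau$ with $\tau\in\mathcal T^\pm$, each occurring at most $m_\tau$ times. Lifting monomial bases of all the quotients gives a topological spanning set of $M^\pm$. The inequalities follow as in Lem. \ref{vol}(i). For $w'=w$ their sum is an equality, so both are equalities.
\end{proof}

\section{The deformation functor}

\subsection{Deformations}
In this subsection $G$ is any locally profinite group and $\ol$ is a complete local noetherian ring with maximal ideal $\m$ and arbitrary residue field $k$. As in \cite{Schmidt}, let $\hat C$ be the category of commutative local pseudocompact $\ol$-algebras with residue field $k$, and let $C$ be the subcategory of artinian ones.

Let $\rho$ be a smooth $G$-representation over $k$. A \emph{deformation} to $A\in\hat C$ is a topologically free pseudocompact $A$-module $M$ with a continuous $A$-linear $G$-action, together with an equivariant isomorphism $k\hat\otimes_AM\cong\rho^\vee$. Let $D_\rho(A)$ be the set of isomorphism classes of deformations. For $A\in C$ the continuous $A$-dual identifies deformations with smooth $A$-free lifts of $\rho$. In particular $D_\rho(k[\epsilon])=\Ext^1_G(\rho,\rho)$.

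\begin{theo}\label{rep}
If $\End_G(\rho)=k$, then $D_\rho$ is represented by a ring $R(G,\ol,\rho)\in\hat C$.
\end{theo}
\begin{proof}
We put lifts into a normal form. Write $\rho=k^{(X)}$ and fix an element of $X$. Let $\mathcal M=\End_\ol(\ol^{(X)})$, let $\mathcal M_0\subset\mathcal M$ consist of the matrices whose diagonal entry at the fixed element is zero, and let $\mathcal M_1=\prod_{g\in G}\mathcal M$. These $\ol$-modules are flat, since $\ol$ is noetherian. For $A\in C$ we have $A\otimes_\ol\mathcal M_1=\prod_G\End_A(A^{(X)})$, so an action of $G$ on $A^{(X)}$ is an element of this module. Choose $x_0\in\mathcal M_1$ lifting $(\rho(g))_g$. By hypothesis the map
\[\partial:k\otimes\mathcal M_0\to k\otimes\mathcal M_1,\qquad\phi\mapsto(\phi\rho(g)-\rho(g)\phi)_g\]
is injective. Choose a linear left inverse $r$. Each $\mathcal M_1/\m^n\mathcal M_1$ is flat, hence free, over the artinian ring $\ol/\m^n$. So $r$ lifts compatibly modulo all $\m^n$, and we obtain $A$-linear maps $r_A:A\otimes\mathcal M_1\to A\otimes\mathcal M_0$, natural in $A\in C$. Call a smooth action $x$ on $A^{(X)}$ lifting $\rho$ \emph{normalized} if $r_A(x-x_0)=0$.

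For every lift $x$ there is a unique $\phi\in\m_A\otimes\mathcal M_0$ such that $(1+\phi)x(1+\phi)^{-1}$ is normalized. This follows by induction on the length of $A$. Indeed, let $\mathfrak t\subseteq\m_A$ be an ideal with $\m_A\mathfrak t=0$. Adding $\psi\in\mathfrak t\otimes\mathcal M_0$ to $\phi$ adds $\partial\psi$ to the conjugate, and so adds $\psi$ to its image under $r_A$.

Every automorphism of $A^{(X)}$ lifting the identity is a scalar multiple of some $1+\phi$. Hence $D_\rho(A)$ is the set of normalized lifts. This set visibly commutes with fiber products in $C$, and $D_\rho(k)$ is a point. By Grothendieck's criterion (cf. \cite{Groth}, A.3, or \cite{Schmidt}, Thm. 3.4) the restriction of $D_\rho$ to $C$ is pro-representable.

Finally let $A\in\hat C$, with discrete artinian quotients $A_j$. Continuous actions on $A^X$, and automorphisms of $A^X$, are the same as compatible families of such over the $A_j$. The normalizing elements $\phi_j$ of an action are compatible, by uniqueness. Therefore $D_\rho(A)=\varprojlim D_\rho(A_j)$.
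\end{proof}

\subsection{The injective case}
We return to $G={\rm PGL}_2(F)$, and $k$ is any field of characteristic $p$. For a set $\mathcal I$ let $\ol[[X_i:i\in\mathcal I]]\in\hat C$ be the projective limit of the power series rings on the finite subsets of $\mathcal I$. On $C$ it represents the functor $h(A)=\bigoplus_{\mathcal I}\m_A$.

\begin{prop}\label{smooth}
Let $\rho$ be admissible with $\End_G(\rho)=k$. Suppose that $\rho$ is injective as a smooth representation of $K$ and of $J$. Then
\[\Ext^1_G(\rho,\rho)\cong\End_I(\rho)/(\End_K(\rho)+\End_J(\rho)),\]
and $R(G,\ol,\rho)\cong\ol[[X_i:i\in\mathcal I]]$, where $\mathcal I$ indexes a basis of this space.
\end{prop}
\begin{proof}
For $\Gamma=K,J$ the $k[[\Gamma]]$-module $\rho^\vee$ is finitely generated and projective. Lifting an idempotent matrix gives a projective $\ol[[\Gamma]]$-module $P_\Gamma$ which reduces to $\rho^\vee$. By projectivity and Nakayama's lemma we may identify $P_K=P_J=:P$ as lifts over $\ol[[I]]$. For the same reason, the restriction to $\Gamma$ of any deformation to $A\in C$ is isomorphic to $A\otimes P_\Gamma$.

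For $\Gamma=K,I,J$ let $U_\Gamma(A)$ be the group of $A[[\Gamma]]$-automorphisms of $A\otimes P$ which lift the identity. Since $G=K*_IJ$, we get
\[D_\rho(A)=U_K(A)\backslash U_I(A)/U_J(A).\]
Taking $A=k[\epsilon]$ gives the first assertion. Choose $\phi_i\in\End_{\ol[[I]]}(P)$ lifting a basis of $D_\rho(k[\epsilon])$. Then $(a_i)\mapsto1+\sum a_i\phi_i$ is a morphism $h\to D_\rho$ which is bijective on tangent spaces. For a small extension $A'\to A$ the map $h(A')\to h(A)$ is surjective. For both functors the nonempty fibers of such a map are torsors under the tangent space. By induction on the length, $h\to D_\rho$ is an isomorphism.
\end{proof}

Write $\Ind_I^K1=1\oplus{\rm St}$. We can now state the main result. Its proof occupies the next two sections.

\begin{theo}\label{main}
Let $F\neq\Q_p$. There is a supersingular representation $\rho_0$ of $G={\rm PGL}_2(F)$ over $\F_p$ with the following properties.
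\begin{itemize}
\item[(i)] Its restrictions to $K$ and $J$ are injective, and its $K$-socle is $1\oplus{\rm St}$. In particular $\delta(\rho_0^\vee)=3[F:\Q_p]$.
\item[(ii)] Let $\ol$ be a complete local noetherian ring whose residue field $k$ has characteristic $p$, and put $\rho=\rho_0\otimes k$. Then $\rho$ is irreducible, $\End_G(\rho)=k$, and
\[R(G,\ol,\rho)\cong\ol[[X_i:i\in\mathcal I]],\]
where $|\mathcal I|=\dim_k\Ext^1_G(\rho,\rho)$ is infinite. If $k$ is finite, then $|\mathcal I|=2^{\aleph_0}$.
\end{itemize}
\end{theo}

\begin{cor}
The ring $R({\rm GL}_2(F),\ol,\rho)$ is not noetherian and has infinite Krull dimension.
\end{cor}
\begin{proof}
The deformations on which the center acts trivially form a subfunctor. So this ring surjects onto $R(G,\ol,\rho)$.
\end{proof}

\section{Growth of irreducible representations}

In this section $k$ is finite and $\pi$ is an irreducible admissible $G$-representation of infinite dimension. We put $M=\pi^\vee$ and $\delta=\delta(M)\geq1$. The only $G$-stable submodules of $M$ are $0$ and $M$.

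\subsection{Faithfulness}
We view elements of completed group algebras as $k$-valued measures, so that they can be pushed forward and multiplied by locally constant functions. The following lemma is known (cf. \cite{Chai}, \cite{Ardakov}); we include a short proof along the lines of the second reference.

\begin{lem}\label{rigid}
A nonzero ideal of $A=k[[\OF]]$ which is stable under an open subgroup of $\OF^\times$ is open.
\end{lem}
\begin{proof}
Passing to minimal primes, it suffices to show that a nonmaximal prime $\pf$ stable under an open subgroup is zero. Let $\nu$ be the valuation of a discrete valuation ring dominating $A/\pf$, and put $r=\min_\xi\nu([\xi]-1)\geq1$. Modulo elements of valuation $>r$ the map $\xi\mapsto[\xi]-1$ is additive. So it can be written as $\sum_ic_i(\xi)y_i$, with nonzero additive maps $c_i:\OF\to\F_p$ and elements $y_i\in A/\pf$ of valuation $r$ whose leading coefficients $\bar y_i$ are linearly independent over $\F_p$.

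Let $z\in\pf$ and $\eta\in\OF$. Let $z_i\in A/\pf$ be the image of the measure $c_i(\eta\xi)\,dz(\xi)$. For large $j$ the element $1+p^j\eta$ preserves $\pf$. Since $[(1+p^j\eta)\xi]=[\xi][\eta\xi]^{p^j}$, we obtain
\[\nu\Big(\sum_iy_i^{p^j}z_i\Big)\geq(r+1)p^j.\]
If some $z_i$ were nonzero, taking lowest terms would give a nontrivial relation $\sum\bar y_i^{p^j}\bar z_i=0$ valid for all large $j$. This contradicts the nonvanishing of the Moore determinant of the $\bar y_i$.

So $\pf$ is stable under multiplication by all functions $\xi\mapsto c_1(\eta\xi)$. These form a nonzero $\OF$-submodule of $\Hom(\OF,\F_p)$, which must contain the simple socle $\Hom(\OF/\varpi,\F_p)$. Hence $\pf$ is stable under all functions on $\OF/\varpi$, and so it is generated by $\pf\cap k[[\varpi\OF]]$. This intersection is again a nonmaximal stable prime. By iteration $\pf$ maps to zero in every $k[\OF/\varpi^j]$, so $\pf=0$.
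\end{proof}

For the unipotent subgroup in place of $H$, the next result is due to Y. Hu, S. Morra and B. Schraen (cf. \cite{HMS}).

\begin{prop}\label{faithful}
The algebra $\La$ acts faithfully on $\pi$.
\end{prop}
\begin{proof}
Let $0\neq x\in\pi^H$. The vectors $t_0^jx$, $j\geq0$, are fixed by the lower triangular subgroup of $H$. So their common annihilator in $k[[n(p^5\OF)]]$ is stable under the diagonal subgroup of $H$. If it were open, $x$ would be fixed by $n(F)$ and $H$, hence by ${\rm SL}_2(F)$, and $\pi$ would have finite dimension. By Lem. \ref{rigid} this annihilator is zero.

Let $H$ act on $p^5\OF$ by fractional linear transformations. The stabilizer of $0$ is the lower triangular subgroup. Suppose that $z\in\La$ kills $\pi$. Applying the previous paragraph to $z\,n(\xi)$ shows that the pushforward of $z$ under $g\mapsto g(\xi)$ vanishes for every $\xi\in p^5\OF$.

Suppose more generally that the pushforward of $z$ under
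\[f_\xi:H\to L:=\OF^r,\qquad g\mapsto(g(\xi),g'(\xi),\dots,g^{(r-1)}(\xi))\]
vanishes for all $\xi$. Let $f'_\xi$ be the derivative with respect to $\xi$. Write $k[[L]]=k[[y]]$, and let $\Phi(y,y')\in k[[L\times L]]$ be the pushforward of $z$ under $(f_\xi,f'_\xi)$. We have $f_{\xi+p^j}\equiv f_\xi+p^jf'_\xi$ modulo $p^{2j}L$ for $j\geq5$. Therefore $\Phi(y,y^{p^j})$ lies in the ideal generated by the $y_i^{p^{2j}}$.

If $\Phi\neq0$, choose a monomial $y^\alpha y'^\beta$ occurring in $\Phi$ with $|\beta|$ minimal. For $p^j>|\alpha|$ no other monomial of $\Phi$ contributes to the coefficient of $y^{\alpha+p^j\beta}$ in $\Phi(y,y^{p^j})$. For large $j$ this is a contradiction, so $\Phi=0$. Thus the vanishing passes from $r$ to $r+1$.

For $r=3$ the map $f_0$ is injective, because a fractional linear transformation is determined by its $2$-jet. Hence $z=0$.
\end{proof}

\subsection{Spaces of homomorphisms}
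\begin{lem}\label{kernel}
For $0\neq z\in\La$ the kernel of $z$ on $\pi(n)$ has dimension $o(n^\delta)$.
\end{lem}
\begin{proof}
Call a subspace $S\subseteq\pi$ \emph{negligible} if $\dim S\cap\pi(n)=o(n^\delta)$. Suppose the lemma is false. Choose a left ideal $\lf\neq0$ which is maximal such that the subspace $\pi[\lf]$ killed by it is not negligible. For $h\in H$ the ideal $\lf_h=\lf h^{-1}$ has the same maximality property, and $\pi[\lf_h]=h\pi[\lf]$.

Suppose there is an infinite sequence $h_1,h_2,\dots$ with $\bigcap_{i<j}\lf_{h_i}\not\subseteq\lf_{h_j}$ for all $j$. The space $h_j\pi[\lf]\cap\sum_{i<j}h_i\pi[\lf]$ is killed by a left ideal strictly larger than $\lf_{h_j}$, so it is negligible. Hence
\[\dim\pi(n)\geq j\dim(\pi[\lf]\cap\pi(n))-o(n^\delta)\]
for each $j$. This is impossible, since $\dim\pi(n)=O(n^\delta)$. So the two-sided ideal $\mathfrak a=\bigcap_h\lf_h$ is a finite intersection of nonzero left ideals. As $\La$ is a noetherian domain, $\mathfrak a\neq0$. The dual of $\pi[\mathfrak a]$ is then an unfaithful quotient of $M$ which is not small.

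Let $\mathcal F$ be the set of submodules $M'\subseteq M$ such that $M/M'$ is unfaithful and has no nonzero small submodule. It is closed under finite intersections, and by the above it contains a proper submodule. The volumes of quotients of $M$ at $w(1,1)$ take only finitely many values. Choose $M_0\in\mathcal F$ such that $M/M_0$ has maximal volume. For $M'\in\mathcal F$ the module $M_0/(M_0\cap M')$ is small, hence zero. So $M_0$ is the smallest element of $\mathcal F$. In particular it is proper and $K$-stable.

The annihilator of $M/M_0$ meets $k[[H^p]]$ nontrivially, since the quotient of $\La$ by it has rank zero. As $\Pi H^p\Pi^{-1}\subseteq H$, the module $M/\Pi M_0$ is unfaithful. Its largest small submodule is $I$-stable and is carried by $\Pi$ to a small submodule of $M/M_0$ (Lem. \ref{conj}), so it is zero. Thus $\Pi M_0\in\mathcal F$, and $M_0$ is $G$-stable. Hence $M_0=0$, which contradicts Prop. \ref{faithful}.
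\end{proof}

For an admissible $H$-representation $S$ put $\rk S:=[I:H]^{-1}{\rm rank}_\La S^\vee$. Our first estimate resembles the rank formula of M. Harris for coinvariants of Iwasawa modules (cf. \cite{Harris}).

\begin{prop}\label{hom}
Let $\Gamma\in\{K,I,J\}$ and let $S$ be an admissible $\Gamma$-representation. Let $V_n=A_n/B_n$ with $\Gamma$-stable subspaces $B_n\subseteq A_n\subseteq\pi(Cn)$, where $C$ is a constant. Then
\[\dim\Hom_\Gamma(V_n,S)=\frac{\rk S}{[\Gamma:I]}\dim V_n+o(n^\delta).\]
\end{prop}
\begin{proof}
Let $0\neq z\in\La$. The kernel and cokernel of an endomorphism of a finite dimensional space have the same dimension. So by Lem. \ref{kernel} and the snake lemma, the kernel of $z$ on $V_n$, and likewise on $V_n^\vee$, has dimension $o(n^\delta)$. Consequently $\dim\Hom_{k[[\Gamma]]}(T,V_n^\vee)=o(n^\delta)$ for every finitely generated $k[[\Gamma]]$-module $T$ of rank zero over $\La$.

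A finite normal subgroup of $\Gamma$ centralizes an open subgroup of $G$, so it is trivial. By \cite{AB}, Thm. A, this implies that $k[[\Gamma]]$ is prime. Its classical ring of quotients $\mathcal Q$ is therefore simple artinian. It is obtained by inverting the nonzero elements of $k[[H']]$, for any open $H'\subseteq H$ normal in $\Gamma$. Hence a finitely generated $k[[\Gamma]]$-module is determined, after tensoring with $\mathcal Q$, by its rank over $\La$.

Put $m=[\Gamma:H]$ and $r={\rm rank}_\La S^\vee$. Clearing denominators gives maps in both directions between $(S^\vee)^m$ and $k[[\Gamma]]^r$ whose cokernels have rank zero. Applying $\Hom_{k[[\Gamma]]}(\cdot,V_n^\vee)$ to them shows that $m\dim\Hom_\Gamma(V_n,S)=r\dim V_n+o(n^\delta)$.
\end{proof}

\subsection{The supersingular case}
The second estimate says that $\pi(n)$ and $\Pi\pi(n)$ have a large intersection.

\begin{prop}\label{overlap}
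If $F\neq\Q_p$ and $\pi$ is supersingular, then
\[\limsup_{n\to\infty}\frac{\dim(\pi(n)+\Pi\pi(n))}{\dim\pi(n)}<\frac{2q}{q+1}.\]
\end{prop}

For the proof we join $w(1,1)$ to $w(\lambda,1/\lambda)$ by a path. Put $\theta_0=1/(q+1)$ and $\theta_1=q/(q+1)$. For $\theta\in[\theta_0,\theta_1]$ define $w(\theta)=w(u,v)$ by
\[u^d=\theta/\theta_0,\qquad v^d=(1-\theta)/\theta_1.\]
We write $\vol_L(\theta)$ and $\pi_\theta(n)$ accordingly. The substitution $(u,v)\mapsto(\lambda v,u/\lambda)$ becomes $\theta\mapsto1-\theta$. By Lem. \ref{conj}, conjugation by $I$ does not change the function $\vol_L(\theta)$, and conjugation by $\Pi$ replaces $\theta$ by $1-\theta$. In particular $\vol_M(\theta_0)=\vol_M(\theta_1)$.

We say that $\tau$ has \emph{type} $(a,b)$ if it has $a$ elements in the first block and $b$ elements in the third. Then $w(u,v)^{-\tau}=u^{-a}v^{-b}w(1,1)^{-\tau}$. Call $\theta$ \emph{pure} if every $\tau$ with nonzero multiplicity for $M$ at $w(\theta)$ has type $(0,d)$ or $(d,0)$. The proposition follows from the next two lemmas.

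\begin{lem}\label{ineq}
Let $d\geq2$. If the inequality of Prop. \ref{overlap} fails, then almost every $\theta$ is pure.
\end{lem}
\begin{proof}
Put
\[\ex(\theta):=\limsup_{n\to\infty}\frac{\delta!}{n^\delta}\dim\frac{\pi(n)+\pi_\theta(n)}{\pi(n)}.\]
The difference $\ex(\theta')-\ex(\theta)$ is at most the bound of Lem. \ref{vol}(ii) for $w=w(\theta)$ and $w'=w(\theta')$. The multiplicities of $M$ are bounded along the path, because its volume is. So Lem. \ref{vol} shows that $\ex$ and $\vol_M$ are Lipschitz functions of $\theta$.

Fix an interior point $\theta$ at which both are differentiable, and let $m_\tau$ be the multiplicities at $w=w(\theta)$. The logarithmic derivatives of $u$ and $v$ are $1/(d\theta)$ and $-1/(d(1-\theta))$. Let $T_i,T'_i$ be independent exponential random variables of mean $1$. For $\tau$ of type $(a,b)$ put
\[Z_\tau=\frac1d\Big(\frac{T'_1+\dots+T'_b}{1-\theta}-\frac{T_1+\dots+T_a}{\theta}\Big).\]
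The majorant in Lem. \ref{vol}(i) touches $\vol_M$ at $\theta$, so the two have the same derivative there. Differentiating the integral in Lem. \ref{vol}(ii) from the right bounds the derivative of $\ex$. This gives
\[\vol_M'(\theta)=\sum_\tau m_\tau w^{-\tau}\,\EE Z_\tau,\qquad\ex'(\theta)\leq\sum_\tau m_\tau w^{-\tau}\,\EE Z_\tau^+.\]
With $\phi(x):=x^+-\theta x=(1-\theta)x^++\theta x^-$ we obtain
\begin{equation}\label{deriv}\big(\ex(\theta)-\theta\vol_M(\theta)\big)'\leq\sum_\tau m_\tau w^{-\tau}\big(\EE\phi(Z_\tau)-1\big).\end{equation}

The variable $dZ_\tau$ is a sum of $\max(a,b)$ independent terms. Of these, $\min(a,b)$ have the form $T'/(1-\theta)-T/\theta$, and the others have the form $T'/(1-\theta)$ or $-T/\theta$. For each term the expectation of $\phi$ equals $1$. This is clear for the last two forms. The first form, conditioned on its sign, has the law of one of the other two, because exponential variables have no memory.

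The function $\phi$ is positively homogeneous and subadditive, and the subadditivity is strict for arguments of opposite signs. Hence $\EE\phi(Z_\tau)\leq\max(a,b)/d$, with strict inequality if $\min(a,b)\geq1$ and $\max(a,b)\geq2$. Since $d\geq2$, the right side of (\ref{deriv}) is $\leq0$, and it is $<0$ unless $\theta$ is pure.

Suppose that the impure $\theta$ have positive measure. Integrating (\ref{deriv}) then gives
\[\ex(\theta_1)<(\theta_1-\theta_0)\vol_M(\theta_0)=\frac{q-1}{q+1}\vol_M(\theta_0).\]
By (\ref{shift}) we have $\Pi\pi(n)\subseteq\pi_{\theta_1}(n+\kappa)$, and the shift by $\kappa$ changes dimensions by $o(n^\delta)$. So the inequality of Prop. \ref{overlap} holds.
\end{proof}

\begin{lem}\label{induced}
Let $d\geq2$. If the pure $\theta$ are dense, then $\pi$ is not supersingular.
\end{lem}
\begin{proof}
Let $\tilde M=\tilde\pi^\vee$ be as in \ref{hull}. The map $M\to\tilde M$ is nonzero and equivariant, hence injective. So $\pi$ is a quotient of the admissible representation $\tilde\pi$. We show that $\tilde\pi$ is parabolically induced.

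\emph{Step 1.} By Lem. \ref{vol}(i), for every module $L$ of dimension $\leq\delta$ the function $(1-\theta)\vol_L(\theta)$ is nonincreasing and $\theta\vol_L(\theta)$ is nondecreasing. By additivity, the property that one of these functions is constant on a given interval passes to subquotients and extensions. So there is a largest submodule $P_\theta\subseteq\tilde M$ for which the first function is constant on $[\theta_0,\theta]$. Likewise there is a largest submodule $Q_\theta$ for which the second is constant on $[\theta,\theta_1]$.

Both are $I$-stable, $P_\theta$ decreases and $Q_\theta$ increases with $\theta$, and $Q_\theta=\Pi P_{1-\theta}$. For $\theta<\theta'$ the module $P_{\theta'}\cap Q_\theta$ has volume zero. Since $\tilde M$ has no nonzero small submodule,
\begin{equation}\label{cap}P_{\theta'}\cap Q_\theta=0\qquad(\theta<\theta').\end{equation}
If $\theta$ is pure, apply Lem. \ref{split} with $\mathcal T^+$ and $\mathcal T^-$ given by the types $(0,d)$ and $(d,0)$. This is allowed because $|\tau\cap\tau'|\leq\delta-d\leq\delta-2$. It shows that $(1-\theta')\vol_{M^+}(\theta')$ and $\theta'\vol_{M^-}(\theta')$ are maximal at $\theta'=\theta$. By monotonicity $M^+\subseteq P_\theta$ and $M^-\subseteq Q_\theta$. Thus
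\begin{equation}\label{sum}P_\theta+Q_\theta=\tilde M\qquad(\theta\text{ pure}).\end{equation}

\emph{Step 2.} Let $\theta>\theta_0$ and $L=P_\theta$. Then $\vol_L(\theta)=v^{-d}\vol_L(\theta_0)$, where $v<1<u$. By Lem. \ref{vol}(i) this forces every $\tau$ with nonzero multiplicity for $L$ at $w(1,1)$ to have type $(0,d)$. For any point $w(u',v')$ of the path, Lem. \ref{conj} and Lem. \ref{vol}(i) now give
\[\vol_{sL}(w(u',v'))=\vol_L(w(v',u'))\leq(u')^{-d}\vol_{sL}(\theta_0).\]
So $sL\subseteq Q_{\theta_0}$. As $K=I\sqcup IsI$, we get
\begin{equation}\label{vertex}gP_\theta\subseteq Q_{\theta_0}\qquad(g\in K\setminus I).\end{equation}
By (\ref{cap}) the sum of the $q+1$ modules $gP_\theta$, $g\in K/I$, is direct. They all have the same volume at $\theta_0$. Hence the nonincreasing function $f(\theta):=\vol_{P_\theta}(\theta_0)/\vol_M(\theta_0)$ satisfies $f\leq\theta_0$ on $(\theta_0,\theta_1)$. For pure $\theta$ in this interval, (\ref{sum}) gives
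\[\frac{\vol_M(\theta)}{\vol_M(\theta_0)}\leq\frac{\theta_1f(\theta)}{1-\theta}+\frac{\theta_1f(1-\theta)}{\theta}.\]
Letting $\theta\to\theta_0$ yields $1\leq\theta_0+(\theta_1/\theta_0)\inf f$. So $f$ is constant, equal to $\theta_0$.

It follows that $P_\theta/P_{\theta'}$ is small for $\theta_0<\theta<\theta'<\theta_1$, and so $P_\theta=P_{\theta'}$ by the maximality of $P_{\theta'}$. Call this module $P$. By (\ref{cap}) and (\ref{sum}) we have $\tilde M=P\oplus\Pi P$. Let $\varepsilon$ be the projection onto $P$. It commutes with $I$, and by (\ref{vertex}) the idempotents $g\varepsilon g^{-1}$, $g\in K/I$, are pairwise orthogonal. The kernel of their sum has volume zero, since $f=\theta_0$, and so it vanishes. Therefore
\begin{equation}\label{idem}\varepsilon+\Pi\varepsilon\Pi^{-1}=1,\qquad\sum_{g\in K/I}g\varepsilon g^{-1}=1.\end{equation}

\emph{Step 3.} The residue disc $D\subset\mathbb P^1(F)$ of $\infty$ has stabilizer $I$ and complement $\Pi D$. The discs $gD$, $g\in K/I$, partition $\mathbb P^1(F)$. By (\ref{idem}), the assignment $gD\mapsto g\varepsilon g^{-1}$, $g\in G$, turns the subdivision of any disc into its $q$ maximal subdiscs into a sum of orthogonal idempotents. After transposing, it makes $\tilde\pi$ a $G$-equivariant module over the locally constant functions on $\mathbb P^1(F)$. Such a module is the space of sections of an equivariant sheaf and is induced from its stalk (cf. \cite{BZ}, 1.14 and 2.23; the arguments apply over any field). Thus $\tilde\pi\cong\Ind_B^GW$ for a smooth representation $W$ of the upper triangular subgroup $B$.

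Since $\tilde\pi$ is admissible, the invariants of $W$ under any compact open subgroup of $B$ have finite dimension. Let $T'$ be a compact open subgroup of the diagonal torus. The groups $T'n(\varpi^j\OF)$, $j\in\Z$, are nested and conjugate under powers of $t_0$. So they all have the same invariants in $W$. Hence $n(F)$ acts trivially, and $W$ is the union of the finite dimensional $B$-stable subspaces $W^{T'}$. The irreducible representation $\pi$ is therefore a quotient of some $\Ind_B^GW^{T'}$. Over $\bar k$ the latter is a successive extension of principal series.
\end{proof}

Remark: For $d=1$ the type $(1,1)$ also gives $\EE\phi(Z_\tau)=1$, and the types $(0,1)$ and $(1,0)$ may meet in codimension one. So both arguments break down for $F=\Q_p$.

\section{Proof of the main result}

Let $k$ be finite, and let $\Omega$ be an admissible $G$-representation whose restriction to $I$ is injective. The ring $\mathcal E=\End_I(\Omega)$ preserves each finite set $\Omega(n)$ and is profinite. We give it the additive Haar measure of total mass $1$. An endomorphism which is the identity on $\Omega^{I_1}$ is injective, hence bijective on each $\Omega(n)$. So these endomorphisms form an open subset of $\mathcal E$ contained in $\mathcal E^\times$.

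For $\sigma\in\mathcal E^\times$ let $\Omega_\sigma$ be the representation of $G=K*_IJ$ on $\Omega$ in which $K$ acts as before and $g\in J$ acts by $\sigma g\sigma^{-1}$. A subspace $\pi$ is a subrepresentation of $\Omega_\sigma$ if and only if, in $\Omega$, the space $\pi$ is $K$-stable and $\sigma^{-1}\pi$ is $J$-stable.

\begin{theo}\label{generic}
Let $F\neq\Q_p$. For almost all $\sigma\in\mathcal E^\times$, no proper subrepresentation of $\Omega_\sigma$ is supersingular.
\end{theo}

We first count truncations of subrepresentations. Write $\Fil=\Fil_{1,1}$. Say that an $H$-stable subspace $S\subseteq\Omega$ has \emph{constant $c$} if its annihilator $S^\perp\subseteq\Omega^\vee$ satisfies
\[S^\perp\cap\Fil^{n+c}\Omega^\vee\subseteq\Fil^nS^\perp\]
for all $n$. By Lem. \ref{vol}(iii) every $S$ has some constant $c\in\N$, and $\sigma^{-1}S$ has the same constant.

Let $\Gamma\in\{K,J\}$ and let $S$ be $\Gamma$-stable. Denote by $S\langle n\rangle$ the $\Gamma$-span of $S(n)$. It equals $S(n)$ for $\Gamma=K$ and $S(n)+\Pi S(n)$ for $\Gamma=J$. Put $n_i=(1+\frac1{2\lambda})^i$ and
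\[h_i^\Gamma(S):=\sum_{j=1}^i\dim\Hom_\Gamma\big(S\langle n_j\rangle/S\langle n_{j-1}\rangle,\ \Omega/S\big).\]

\begin{lem}\label{count}
For each $c$ there are $i_c$ and $N_c$ with the following property. Let $i\geq i_c$ and $B\in\R$. As $S$ runs through the $\Gamma$-stable subspaces of $\Omega$ with constant $c$ and $h_i^\Gamma(S)\leq B$, the space $S(n_i)$ takes at most $N_c|k|^B$ values.
\end{lem}
\begin{proof}
Put $m=n_{j-1}$, $n=n_j$ and $l=n-m+c=m/(2\lambda)+c$. By (\ref{shift}) there is $i_c$ such that $\Omega\langle l\rangle\subseteq\Omega(m)$ for $j>i_c$. Fix such a $j$. Let $S_1,S_2$ be $\Gamma$-stable with constant $c$, and suppose $S_1(m)=S_2(m)$. Then $S_2^\perp\subseteq S_1^\perp+\Fil^m\Omega^\vee$, and so
\[S_2^\perp\cap\Fil^l\Omega^\vee\subseteq\Fil^{n-m}S_2^\perp\subseteq S_1^\perp+\Fil^n\Omega^\vee.\]
Dually $S_1(n)\subseteq S_2+\Omega(l)$. The same holds with $S_1$ and $S_2$ exchanged.

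Thus for $x\in S_1\langle n\rangle$ there is $y\in\Omega\langle l\rangle$ with $x+y\in S_2$. It is unique modulo $S_2\cap\Omega\langle l\rangle=S_1\cap\Omega\langle l\rangle$. So $x\mapsto y+S_1$ defines a $\Gamma$-homomorphism
\[\psi:S_1\langle n\rangle/S_1\langle m\rangle\longrightarrow\Omega/S_1.\]
The exchanged inclusion shows that
\[S_2(n)=\{x+y:\ x\in S_1(n),\ y\in\Omega\langle l\rangle,\ y+S_1=\psi(x)\}.\]
Hence, for fixed $S_1$, the number of possible $S_2(n)$ is at most the cardinality of $\Hom_\Gamma(S_1\langle n\rangle/S_1\langle m\rangle,\Omega/S_1)$.

Consider the forest whose vertices of level $j\geq i_c$ are the spaces $S(n_j)$, for all $\Gamma$-stable $S$ with constant $c$. The parent of $S(n_j)$ is $S(n_{j-1})$. Let $N_c$ be the number of subspaces of $\Omega(n_{i_c})$. Choose a root uniformly at random, then a child uniformly at random, and so on. By the previous paragraph, $S(n_i)$ is reached with probability at least $N_c^{-1}|k|^{-h_i^\Gamma(S)}$. The probabilities at level $i$ add up to $1$, and the lemma follows.
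\end{proof}

\begin{proof}[Proof of Thm. \ref{generic}]
Fix positive integers $c,\delta$ and rational numbers $\alpha,\beta,\gamma$ with $\alpha+\beta<\gamma$. Let $\mathcal B_i$ be the set of those $\sigma$ for which $\Omega_\sigma$ has a subrepresentation $\pi$ with constant $c$ such that
\begin{gather*}h_i^K(\pi)\leq\alpha n_i^\delta,\qquad h_i^J(\sigma^{-1}\pi)\leq\beta n_i^\delta,\\
\dim\Hom_I(\pi(n_i),\Omega)-\dim\Hom_I(\pi(n_i),\pi)\geq\gamma n_i^\delta.\end{gather*}
Put $W=\pi(n_i)$ and $W'=(\sigma^{-1}\pi)(n_i)=\sigma^{-1}W$. For $i\geq i_c$, Lem. \ref{count} leaves at most $N_c^2|k|^{(\alpha+\beta)n_i^\delta}$ possibilities for the pair $(W,W')$. Given the pair, $\sigma$ lies in the subgroup $\{\phi\in\mathcal E:\phi W'\subseteq W\}$. The restriction map $\mathcal E\to\Hom_I(W',\Omega)$ is surjective, by injectivity of $\Omega$, and $W'\cong W$. So this subgroup has index at least $|k|^{\gamma n_i^\delta}$.

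The outer measure of $\mathcal B_i$ is therefore at most $N_c^2|k|^{(\alpha+\beta-\gamma)n_i^\delta}$, which tends to $0$. Hence the $\sigma$ which lie in $\mathcal B_i$ for all large $i$ form a null set. There are only countably many choices of $(c,\delta,\alpha,\beta,\gamma)$. It remains to show that $\sigma$ lies in one of these null sets whenever $\Omega_\sigma$ has a proper supersingular subrepresentation $\pi$.

Let $\delta=\delta(\pi^\vee)$ and $r=\rk(\Omega/\pi)=\rk\Omega-\rk\pi$. We have $r>0$, because $\pi^\perp$ is a nonzero submodule of the free module $\Omega^\vee$. The map $\sigma:\Omega\to\Omega_\sigma$ is $J$-equivariant, so $h_i^J(\sigma^{-1}\pi)$ may be computed from $\pi\subset\Omega_\sigma$. Apply Prop. \ref{hom} to each term of the sums $h_i^\Gamma$; this is allowed by (\ref{shift}). The main terms telescope, and the errors add up to $o(n_i^\delta)$ because the $n_j$ grow geometrically. Up to such errors,
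\begin{gather*}h_i^K(\pi)=\frac r{q+1}\dim\pi(n_i),\qquad h_i^J(\sigma^{-1}\pi)=\frac r2\dim(\pi(n_i)+\Pi\pi(n_i)),\\
\dim\Hom_I(\pi(n_i),\Omega)-\dim\Hom_I(\pi(n_i),\pi)=r\dim\pi(n_i).\end{gather*}
The quotient $\dim\pi(n)/n^\delta$ has a positive limit, and $\frac1{q+1}+\frac12\cdot\frac{2q}{q+1}=1$. So the strict inequality in Prop. \ref{overlap} allows us to choose $\alpha+\beta<\gamma$ such that $\sigma\in\mathcal B_i$ for all large $i$.
\end{proof}

We now choose $\Omega$. The construction is that of \cite{PasCoeff} and \cite{BP}, \S9, with some care taken for $p=2$.

\begin{lem}\label{start}
There is an admissible $G$-representation $\Omega$ over $\F_p$ which is injective over $K$ and over $J$ and has $K$-socle $1\oplus{\rm St}$, such that $\Pi$ exchanges basis vectors $x_0$ of $1$ and $x_1$ of ${\rm St}^I$.
\end{lem}
\begin{proof}
Let $\Omega_K$ be the injective envelope of the $K$-representation $1\oplus{\rm St}$. It is admissible. Put $V=\Omega_K^{I_1}$. This is a representation of $I/I_1\cong\F_q^\times$, a group on which $\Pi$ acts by inversion. Over $\bar\F_p$, the multiplicity of a character $\chi$ in $V$ is the number of composition factors of $\Ind_I^K\chi$ isomorphic to $1$ or ${\rm St}$. The representations $\Ind_I^K\chi$ and $\Ind_I^K\chi^{-1}$ have the same composition factors. Therefore $V\cong V^\Pi$, and $V^I$ has the basis $x_0,x_1$.

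We extend $V$ to $J/I_1$. Let $\Pi$ exchange $x_0$ and $x_1$, and decompose the complement of $V^I$ into irreducible summands $V'$. Those with $V'\not\cong V'^\Pi$ can be grouped into pairs $V'\oplus V'^\Pi=\Ind_I^JV'$. If $V'\cong V'^\Pi$, then $V'$ is a quotient field of $\F_p[I/I_1]$ on which inversion induces an automorphism, and we let $\Pi$ act by it.

The resulting representation of $J/I_1$ is injective. For odd $p$ this holds because the group has order prime to $p$. For $p=2$ the order of $I/I_1$ is odd, so the automorphisms above are nontrivial. By the normal basis theorem $V$ is then free over the group ring of the Sylow subgroup $\langle\Pi\rangle$.

The injective envelope $\Omega_J$ of the $J$-representation $V$ therefore satisfies $\Omega_J^{I_1}=V$. The restrictions of $\Omega_K$ and $\Omega_J$ to $I$ are both injective envelopes of $V$. Gluing them along an isomorphism which is the identity on $V$ gives $\Omega$.
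\end{proof}

\begin{proof}[Proof of Thm. \ref{main}]
Take $\Omega$ as in Lem. \ref{start}. The $\sigma$ which are the identity on $\Omega^{I_1}$ have positive measure, so one of them satisfies the conclusion of Thm. \ref{generic}. Let $\rho_0\subseteq\Omega_\sigma$ be the subrepresentation generated by $x_0$.

For any field $k\supseteq\F_p$, a nonzero subrepresentation of $\Omega_\sigma\otimes k$ meets the $K$-socle. So it contains $x_0$ or $x_1$, and hence both. Thus $\rho=\rho_0\otimes k$ is irreducible. Since $\rho^K=kx_0$, we also have $\End_G(\rho)=k$.

The spherical Hecke operator $T$ sends $x_0$ to
\[\sum_{g\in K/I}g\Pi x_0=\sum_{g\in K/I}gx_1\in{\rm St}^K=0.\]
So $\rho_0$ is a quotient of $(\text{c-Ind}_K^G1)/T$. By the classification of Barthel and Livn\'e (cf. \cite{BL}), no irreducible quotient of this representation over $\bar\F_p$ is a subquotient of a principal series. Hence $\rho_0$ is supersingular. By the choice of $\sigma$ we have $\rho_0=\Omega_\sigma$, which proves (i).

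The dual of $\rho$ is projective over $k[[K]]$ and $k[[J]]$, by base change. So Prop. \ref{smooth} applies, and it remains to determine the dimension of $\Ext^1_G(\rho,\rho)$. Put $W_n=\rho_0(n)\otimes k$. By injectivity, $\End_I(\rho)/(\End_K(\rho)+\End_J(\rho))$ surjects onto the cokernel of
\[\Hom_K(W_n,\rho)\oplus\Hom_J(W_n+\Pi W_n,\rho)\longrightarrow\Hom_I(W_n,\rho).\]
The dimensions of these three spaces do not depend on $k$. By Prop. \ref{hom} for $\pi=\rho_0$, the cokernel has dimension at least
\[\rk\rho_0\cdot\Big(\frac q{q+1}\dim W_n-\frac12\dim(W_n+\Pi W_n)\Big)-o(n^{3d}).\]
This tends to infinity by Prop. \ref{overlap}. If $k$ is finite, $\Ext^1_G(\rho,\rho)$ is thus an infinite quotient of the compact metrizable group $\End_I(\rho)$ by a closed subgroup. Its cardinality, and hence its dimension, is $2^{\aleph_0}$.
\end{proof}

\section{Applications to $p$-adic Banach space representations}

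Let $F\neq\Q_p$, let $\ol$ be the ring of integers of a finite extension $E$ of $\Q_p$, and let $\rho$ be as in Thm. \ref{main}. A \emph{unitary lift} of $\rho$ is an $E$-Banach space representation $V$ of $G$ with an invariant norm, taking values in $|E|$, whose unit ball $V^0$ satisfies $V^0/\m V^0\cong\rho$. By \cite{Schmidt}, Thm. 6.2, the duality $V\mapsto\Hom_\ol(V^0,\ol)$ of \cite{ST} identifies the isomorphism classes of unitary lifts with the $\ol$-valued points of $R(G,\ol,\rho)$.

\begin{theo}
The isomorphism classes of unitary lifts of $\rho$ correspond bijectively to the families $(a_i)_{i\in\mathcal I}$ in $\m$ which tend to zero, where $|\mathcal I|=2^{\aleph_0}$. Every such lift $V$ is admissible and absolutely topologically irreducible. Its restriction to $H$ is a finite direct sum of copies of the space $C(H,E)$ of continuous functions. Its locally $\Q_p$-analytic vectors do not have an infinitesimal character.
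\end{theo}
\begin{proof}
The first assertion describes the continuous $\ol$-valued points of $\ol[[X_i:i\in\mathcal I]]$. The module $\Hom_\ol(V^0,\ol)$ is compact and $\ol$-flat, and its reduction $\rho^\vee$ is free of finite rank $r\geq1$ over $k[[H]]$. By Nakayama's lemma it is free of rank $r$ over $\ol[[H]]$. Hence $V|_H\cong C(H,E)^r$, and $V$ is admissible.

Let $V'\neq0$ be a closed invariant subspace. The image of $V'\cap V^0$ in $\rho$ is nonzero, hence equal to $\rho$. By completeness $V'=V$. The same argument applies after any finite extension of $E$.

Finally, the locally analytic vectors of $C(H,E)$ include the constant functions and the matrix coefficients of the adjoint representation on the semisimple $\Q_p$-Lie algebra of $H$. The Casimir element of the Killing form acts on the former by $0$ and on the latter by $1$.
\end{proof}

\end{document}
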